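\documentclass{amsart}
\usepackage{amsmath,amssymb,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Omb}{\overline{\Omega}}
\newcommand{\cdh}{\mathrm{cdh}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
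\DeclareMathOperator{\Fil}{Fil}

\title[Differential forms and finite covers]{A finite cover description of differential forms and multiplier ideals over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a normal variety $X$ over a number field or over $\overline{\QQ}$, we produce a finite Galois cover whose invariant K\"ahler forms, modulo torsion, are exactly the h-differentials of $X$. In particular, a form of top degree extends to a resolution of singularities if and only if it becomes a K\"ahler form on a finite cover. As applications, we describe multiplier ideals and characterize rational and klt singularities using only finite covers. We also show that every h-differential on an affine $X$ is induced by a family of zero-cycles in affine space. The analogue of the main theorem for $\CC$-linear forms on complex varieties is false.
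\end{abstract}
\maketitle

\section{Introduction}

The differential forms on the quotient of a smooth variety by a finite group are the invariant K\"ahler forms upstairs \cite{Kni73,Bri98}. This description is the basis of the Hodge theory of orbifolds \cite{Ste77}, and it underlies Mumford's construction of the forms induced by a family of zero-cycles \cite{Mum69}. On a general singular variety $X$ of characteristic zero, one works instead with sheaves defined through resolution of singularities. In top degree, this is the Grauert--Riemenschneider sheaf $\pi_*\omega_Y$, where $\pi\colon Y\to X$ is a resolution \cite{GR70}. In arbitrary degree, it is the sheaf $\Omega^q_{X,h}$ of \emph{h-differentials} of Huber--J\"order, obtained by sheafifying K\"ahler forms in the h-topology \cite{HJ14}.

In this paper, we ask whether the description by finite covers persists for arbitrary singularities. In characteristic $p$, finite covers do the work of resolutions: Blickle--Schwede--Tucker compute test ideals from the trace maps $f_*\omega_{X'}\to\omega_X$ of finite covers $f\colon X'\to X$ \cite{BST15}. In characteristic zero, these trace maps are surjective whenever $X$ is normal. For this reason, the formula for multiplier ideals in \cite{BST15} and the splitting criteria for rational singularities in \cite{Kov00,Bha12} use proper maps that are not finite. These results leave open the following:

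\begin{question}\label{q:main}
In characteristic zero, can the Grauert--Riemenschneider sheaf, the h-differentials, and the multiplier ideals of a normal variety be recovered from the differential forms on its finite covers?
\end{question}

We show that they can when the base field is algebraic over $\QQ$, provided one uses the K\"ahler forms of the cover in place of its canonical sheaf. By a \emph{finite cover} we mean a finite surjective map of normal varieties, and we write $\Omb^q_{X}$ for the quotient of $\Omega^q_X$ by its torsion. Our main result is the following:

\begin{theorem}\label{thm:main}
Let $X$ be a normal variety of dimension $n$ over a field $k$ that is algebraic over $\QQ$. There is a finite Galois cover $f\colon X'\to X$, with group $G$, such that:
\begin{enumerate}
\item We have $\Omega^q_{X,h}=(f_*\Omb^q_{X'})^G$ for all $q\ge0$.
\item We have $\pi_*\omega_Y=(f_*\Omb^n_{X'})^G$ for any resolution $\pi\colon Y\to X$.
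\item The same equalities hold for every finite Galois cover of $X$ that factors through $X'$.
\end{enumerate}
\end{theorem}

The equalities are of sheaves of rational forms. Concretely, if $X=\Spec R$, then every $n$-form that is regular on a resolution can be written as a finite sum
\[ \sum a_0\,da_1\wedge\cdots\wedge da_n \]
in which the $a_i$ are algebraic functions that are integral over $R$.

We find the functions $a_i$ as the coordinates of an algebraic cycle. In more detail: let $V$ be the complement of a point in $\PP^{q+1}$, and let $H\subseteq V$ be a hyperplane. By descent, an h-differential $\alpha$ of degree $q$ determines a class of Adams weight $q+1$ in $K_0(X\times V)$. Since $H$ has dimension $q$, this class can be moved off $X\times H$, locally on $X$. What remains is a cycle in $X\times\Aff^{q+1}$ whose closure is finite over $X$. We then use a universal Koszul complex to recover $\alpha$, up to a K\"ahler form on $X$, by summing a polynomial form over the branches of this cycle.

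The simplest case of Theorem~\ref{thm:main} is the cone $xy=z^2$, where $dx\wedge dy/z$ becomes $4\,du\wedge dv$ after setting $(x,y,z)=(u^2,v^2,uv)$. The cone over a smooth cubic surface over $\overline{\QQ}$ has no smooth finite cover, because it is not $\QQ$-factorial. Nevertheless, the generator of its canonical module becomes a K\"ahler form on some finite cover. This can fail for a cubic surface with a transcendental modulus (Example~\ref{ex:cubic}), so the hypothesis on $k$ cannot be dropped.

The descent theorem that we use originates in work of Goodwillie \cite{Goo86} and Corti\~nas--Haesemeyer--Schlichting--Weibel \cite{CHSW08,CHW09}, and we quote it in the form given by Elmanto--Morrow \cite{EM}. That K-theory measures the difference between K\"ahler forms and h-differentials is due to Corti\~nas--Haesemeyer--Walker--Weibel \cite{CHWW10}. The idea of representing forms by zero-cycles appears, over a field, in the additive Chow groups of Bloch--Esnault \cite{BE03}.

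Write $\Omega^{[q]}_X$ for the reflexive hull of $\Omega^q_X$. Kebekus--Schnell prove that $\Omega^q_{X,h}=\Omega^{[q]}_X$ when $X$ has rational singularities \cite[Cor.~1.12]{KS21}, extending the klt case \cite{HJ14}. Theorem~\ref{thm:main} therefore extends the classical formula for quotient singularities to all rational singularities:

\begin{corollary}\label{cor:rational}
Let $X$ be as in Theorem~\ref{thm:main}, and assume $X$ is Cohen--Macaulay. The following are equivalent:
\begin{enumerate}
\item $X$ has rational singularities.
\item There is a finite Galois cover $f\colon X'\to X$, with group $G$, such that $\Omega^{[q]}_X=(f_*\Omb^q_{X'})^G$ for all $q$.
\item There is a finite cover $f\colon X'\to X$ such that $\omega_X\subseteq f_*\Omb^n_{X'}$.
\end{enumerate}
\end{corollary}

Over $\overline{\QQ}$, this gives a short new proof of the theorem of Hara and Mehta--Srinivas that rational singularities have $F$-rational reductions \cite{Har98,MS97}; see Remark~\ref{rem:HMS}. We also deduce that, on an affine $X$, every h-differential arises from Mumford's construction (Corollary~\ref{cor:sym}).

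Our last application is a formula for multiplier ideals. To state it, let $X=\Spec R$, let $K$ be the fraction field of $R$, and let $R^+$ be the integral closure of $R$ in an algebraic closure $\overline K$. Let $\Delta$ be an effective $\QQ$-divisor, and suppose $\sigma$ is a rational $m$-canonical form with divisor $-m\Delta$. Such a form exists locally whenever $K_X+\Delta$ is $\QQ$-Cartier. Choose a root $\sigma^{1/m}\in\Omega^n_{\overline K}$, and write $\Omb^n_{R^+}$ for the image of $\Omega^n_{R^+}$ in $\Omega^n_{\overline K}$.

\begin{theorem}\label{thm:multiplier}
Let $X=\Spec R$ be as in Theorem~\ref{thm:main}, and let $\Delta$ and $\sigma$ be as above. The multiplier ideal of $(X,\Delta)$ is
\[ \cJ(X,\Delta)=\{u\in R : u\,\sigma^{1/m}\in\Omb^n_{R^+}\}. \]
In particular, $(X,\Delta)$ is klt if and only if $\sigma^{1/m}$ is a K\"ahler form on a finite cover of $X$.
\end{theorem}

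Our argument gives no bound on the degree of the cover, and it says nothing about torsion forms. We therefore pose the following:

\begin{question}
With $R$ as above, is $\Omega^q_{R^+}$ torsion-free?
\end{question}

A positive answer, combined with Theorem~\ref{thm:main}, would identify the h-differentials of $X$ with the Galois invariants of $\Omega^q_{R^+}$ itself.

\subsection*{Overview}
In \S\ref{sec:warmup}, we illustrate the method in degree $q=0$. We prove Theorem~\ref{thm:main} and Corollary~\ref{cor:rational} in \S\ref{sec:forms}, and Theorem~\ref{thm:multiplier} in \S\ref{sec:klt}.

\section{Warm-up: the case of functions}\label{sec:warmup}

This section is not used later. In degree $0$, the h-differentials are the functions on the seminormalization, so there is something to see only when $X$ is not normal. Let $(R,\mathfrak m)$ be the local ring of $k[s^2,s^3]$ at the origin, let $R'$ be its normalization, and let $I=s^2R'$ be the conductor. The function $\alpha=s$ is an h-differential that does not lie in $R$.

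Glue the trivial line bundles over $R'[t]$ and $(R/I)[t]$ along the unit $1+\alpha t$ of $(R'/I)[t]$. The result is Schanuel's nontrivial line bundle over $R[t]$. Like any line bundle, it is trivial near the point $(\mathfrak m,t)$, and hence near the section $t=0$. A trivialization consists of units $u$ and $u_0$, defined near $t=0$ over $R'$ and $R/I$ respectively, such that
\[ u\equiv(1+\alpha t)\,u_0 \pmod I. \]
Over an algebraic closure of the fraction field, write $u=c\prod(1-z_it)^{n_i}$. The $z_i$ are integral over $R$, because the divisor of $u$ avoids $t=0$. Taking logarithmic derivatives at $t=0$ gives
\[ \alpha\equiv-\sum n_iz_i \pmod R. \]

\begin{remark}
It was clear from the start that $\alpha$ is integral over $R$. However, each step above has an analogue in degree $q$:
\begin{enumerate}
\item The line bundle becomes a class of weight $q+1$ in $K_0$, and $u$ becomes a class in $K_1$.
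\item The point $t=0$ becomes a hyperplane in $\PP^{q+1}$, and local triviality becomes Lemma~\ref{lem:moving}.
\item The factorization of $u$ becomes Proposition~\ref{prop:cycles}.
\end{enumerate}
\end{remark}

\section{Forms of arbitrary degree}\label{sec:forms}

\begin{convention}
The field $k$ is algebraic over $\QQ$, and varieties are integral and separated. Unless stated otherwise, differentials and products of schemes are taken over $\QQ$. For a $k$-scheme $T$, we have $\Omega^q_{T/\QQ}=\Omega^q_{T/k}$. This is where the hypothesis on $k$ enters.
\end{convention}

\subsection{Descent and Adams weights}

We recall the properties of h-differentials that we need from \cite[Thm.~3.6, Prop.~4.2]{HJ14} and \cite[Thm.~1.1]{HK18}. The sheafifications of $\Omega^q$ in the h- and cdh-topologies agree, so
\[ \Gamma(X,\Omega^q_{X,h})=H^0_\cdh(X,\Omega^q). \]
On a $k$-variety $X$ of dimension $n$, the sheaf $\Omega^q_{X,h}$ is coherent and torsion-free, and it equals $\Omega^q_X$ on the smooth locus. Moreover, $\Omega^n_{X,h}=\pi_*\omega_Y$ for any resolution $\pi\colon Y\to X$.

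\begin{lemma}\label{lem:easy}
If $f\colon X'\to X$ is a finite Galois cover with group $G$, then
\[ (f_*\Omb^q_{X'})^G\subseteq(f_*\Omega^q_{X',h})^G=\Omega^q_{X,h}. \]
\end{lemma}
\begin{proof}
The inclusion holds because $\Omega^q_{X',h}$ is torsion-free. The maps $f$ and $G\times X'\to X'\times_XX'$ are finite and surjective, so they are h-covers. The equality is then the sheaf condition.
\end{proof}

Given a Noetherian $\QQ$-scheme $T$, let $L\Omega^w$ denote the $w$th derived exterior power of its cotangent complex over $\QQ$. Let
\[ \Fil^w(T)=R\Gamma(T,\widehat{L\Omega}{}^{\ge w}) \]
denote the Hodge filtration on its Hodge-completed derived de Rham cohomology. There are natural exact triangles
\begin{equation}\label{eq:hodge}
\Fil^{w+1}(T)\to\Fil^w(T)\to R\Gamma(T,L\Omega^w)[-w].
\end{equation}
We write $\Fil^w_\cdh$ for the cdh-sheafification of $\Fil^w$, and $K_i(T)^{(w)}$ for the subspace of $K_i(T)_\QQ$ of Adams weight $w$.

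\begin{theorem}[{\cite[Thms.~1.1(2), 1.4(4), 1.6]{EM}}]\label{thm:EM}
For $w\ge0$ and a Noetherian $\QQ$-scheme $T$, there is a homotopy cartesian square of complexes of $\QQ$-vector spaces, natural in $T$,
\[
\begin{CD}
\QQ(w)(T) @>>> \Fil^w(T)\\
@VVV @VVV\\
\QQ(w)^{\Aff}(T) @>>> \Fil^w_\cdh(T)
\end{CD}
\]
with the following properties:
\begin{enumerate}
\item There are natural isomorphisms $H^{2w-i}(\QQ(w)(T))\cong K_i(T)^{(w)}$.
\item If $T$ is regular, then the vertical maps are quasi-isomorphisms.
\end{enumerate}
\end{theorem}

Fix $q\ge0$. The square with $w=q+1$ gives a natural exact sequence
\begin{multline}\label{eq:MV}
H^{2q+1}(\QQ(q+1)^{\Aff}(T))\oplus H^{2q+1}(\Fil^{q+1}(T))\\
\longrightarrow H^{2q+1}(\Fil^{q+1}_\cdh(T))\xrightarrow{\ \partial\ }K_0(T)^{(q+1)}.
\end{multline}
The triangle \eqref{eq:hodge} and the map $L\Omega^{q+1}\to\Omega^{q+1}$ give a natural map
\begin{equation}\label{eq:edge}
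H^{2q+1}(\Fil^{q+1}(T))\to H^q(T,\Omega^{q+1}).
\end{equation}
If $T$ is smooth and quasi-projective over a field of characteristic zero, then $K_1(T)_\QQ$ is the direct sum of its weight spaces \cite{Sou85}. In this case, we define
\[ \ch\colon K_1(T)_\QQ\to K_1(T)^{(q+1)}\to H^{2q+1}(\Fil^{q+1}(T))\to H^q(T,\Omega^{q+1}) \]
by composing the projection, the top map of the square, and \eqref{eq:edge}. We will use only that $\ch$ is linear and commutes with pullback along arbitrary morphisms between such schemes.

\subsection{A moving lemma}

The next lemma is standard; the reduction to Grassmannians is as in \cite{Ful75}.

\begin{lemma}\label{lem:moving}
Let $T$ be a quasi-projective $k$-variety, let $\beta\in K_0(T)^{(w)}$, and let $C\subseteq T$ be a closed subset of dimension less than $w$. The class $\beta$ vanishes on an open neighborhood of $C$.
\end{lemma}
\begin{proof}
A multiple of $\beta$ is a difference of two vector bundles, and these become globally generated after twisting by a very ample line bundle. Thus $\beta=\varphi^*\beta_0$, where $\varphi\colon T\to M$ is a morphism to a product of three Grassmannians over $k$, and $\beta_0\in K_0(M)_\QQ$. Since $\varphi^*$ commutes with Adams operations, we may replace $\beta_0$ by its component of weight $w$.

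By Grothendieck--Riemann--Roch, $\beta_0$ is then a linear combination of structure sheaves of subvarieties of codimension at least $w$. Hence it vanishes off a closed subset $W\subseteq M$ of codimension at least $w$. A product of general linear groups acts transitively on $M$ and trivially on $K_0(M)$, so $\beta_0$ also vanishes off each translate $gW$ by a $k$-point $g$ of this group. For general $g$, a dimension count shows that $gW$ misses $\varphi(C)$. The complement of $\varphi^{-1}(gW)$ is the required neighborhood.
\end{proof}

\subsection{Constructing forms from zero-cycles}

Give $\PP^{q+1}_\QQ$ the coordinates $x_0,\dots,x_q,t$. Let $H\cong\PP^q$ be the hyperplane $t=0$. Its complement is $\Aff^{q+1}$, with coordinates $x_i/t$ and origin $o=[0:\cdots:0:1]$. Set
\[ V=\PP^{q+1}\setminus\{o\}. \]
Projection from $o$ exhibits $V$ as the total space of a line bundle $p\colon V\to H$ with zero section $H$. Let $\theta=t\,\partial/\partial t$ be the Euler vector field of this bundle. Let $\eta\in H^q(V,\OO_V)$ be the class of the \v{C}ech cocycle
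\[ \frac{t^{q+1}}{x_0\cdots x_q} \]
for the cover of $V$ by the open sets $x_i\ne0$.

Let $A$ be a $\QQ$-algebra, and let $U\subseteq V_A$ be an open set containing $H_A$. The structure sheaf of the subscheme $t^{q+2}=0$ of $U$ is $\bigoplus_{i=0}^{q+1}\OO_{H_A}(-i)\,t^i$. We thus have $A$-linear maps of sheaves on $U$
\[
\Omega^{q+1}_U\xrightarrow{\ \iota_\theta\ }\Omega^q_U\longrightarrow\Omega^q_A\otimes_A\OO_U\longrightarrow\Omega^q_A\otimes_A\OO_{H_A}(-q-1).
\]
The first is contraction with $\theta$, the second is the projection to forms relative to $V$, and the third extracts the coefficient of $t^{q+1}$. The space $H^q(H,\OO(-q-1))$ has basis $1/(x_0\cdots x_q)$, so applying $H^q$ gives a map
\[ \Lambda\colon H^q(U,\Omega^{q+1})\to\Omega^q_A. \]
By construction, $\Lambda$ commutes with shrinking $U$ and with base change in $A$.

\begin{lemma}\label{lem:Lambda}
The map $\Lambda$ has the following properties:
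\begin{enumerate}
\item It vanishes on $p^*H^q(H_A,\Omega^{q+1})$.
\item For $\alpha\in\Omega^q_A$, we have $\Lambda(d(\eta\alpha))=(q+1)\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
Contraction with $\theta$ kills forms pulled back along $p$, which gives (1). It also kills $\alpha$ and $d\alpha$. Hence $\iota_\theta d(\eta\alpha)=\theta(\eta)\alpha=(q+1)\eta\alpha$ as \v{C}ech cocycles, which gives (2).
\end{proof}

\begin{proposition}\label{prop:cycles}
There is a polynomial form $\lambda\in\Omega^q_{\QQ[z_0,\dots,z_q]}$ with the following property. Let $F$ be an algebraically closed field of characteristic zero, let $Z\subseteq F^{q+1}\setminus\{o\}$ be a finite set, and let $\gamma\in K_1(V_F\setminus Z)_\QQ$. There are rational numbers $n_z$ such that
\[ \Lambda(\ch\gamma)=\sum_{z\in Z}n_z\,z^*\lambda\quad\text{in }\Omega^q_F. \]
Here, $z^*$ is induced by the map $\QQ[z_0,\dots,z_q]\to F$ given by the coordinates of $z$.
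\end{proposition}
\begin{proof}
We use the localization sequence
\[ K_1(T)\to K_1(T\setminus W)\to K_0(T\text{ on }W)\to K_0(T), \]
which is exact and compatible with pullback \cite[Thm.~7.4]{TT90}.

Set $A=\QQ[z_0,\dots,z_q]$, and let $\cK$ be the Koszul complex on $V_A$ of the linear forms
\[ x_0-z_0t,\ \dots,\ x_q-z_qt. \]
Their common zero locus $\Gamma\subseteq V_A$ is disjoint from $H_A$. The terms of $\cK$ are those of the Koszul complex of $x_0,\dots,x_q$, which is exact on $V_A$. Thus $[\cK]=0$ in $K_0(V_A)$, and we may choose $\gamma_A\in K_1(V_A\setminus\Gamma)$ with boundary $[\cK]\in K_0(V_A\text{ on }\Gamma)$. Define
\[ \lambda=\Lambda(\ch\gamma_A)\in\Omega^q_A. \]

For $z\in Z$, let $\gamma_z\in K_1(V_F\setminus\{z\})$ be the base change of $\gamma_A$ along $z$. The complex $\cK$ pulls back to a resolution of $\OO_z$, so $\gamma_z$ has boundary $[\OO_z]$. By naturality, $\Lambda(\ch\gamma_z)=z^*\lambda$.

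Since $V_F$ is smooth, $K_0(V_F\text{ on }Z)$ is freely generated by the classes $[\OO_z]$. Write the boundary of $\gamma$ as $\sum n_z[\OO_z]$. The class $\gamma-\sum n_z\gamma_z$ on $V_F\setminus Z$ has boundary zero, so it extends to $V_F$. By homotopy invariance, $K_1(V_F)=p^*K_1(H_F)$. Lemma~\ref{lem:Lambda}(1) now shows that $\Lambda\circ\ch$ vanishes on $\gamma-\sum n_z\gamma_z$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We first treat a single form near a single point.

\begin{proposition}\label{prop:local}
Let $X=\Spec R$ be a normal affine $k$-variety, let $x\in X$ be a closed point, and let $\alpha\in\Gamma(X,\Omega^q_{X,h})$. After replacing $X$ by an affine neighborhood of $x$, there is a finite cover $\Spec S\to X$ such that $\alpha\in\Omb^q_S$.
\end{proposition}
\begin{proof}
Set $T=X\times V$. By resolution of singularities, every $k$-scheme of finite type is smooth locally in the cdh-topology. Hence $L\Omega^q$ and $\Omega^q$ have the same cdh-cohomology on such schemes. The sheafification of \eqref{eq:hodge}, with $w=q$, therefore has a connecting map
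\[ \delta\colon H^q_\cdh(T,\Omega^q)\to H^{2q+1}(\Fil^{q+1}_\cdh(T)). \]
The pullbacks of $\eta$ and $\alpha$ have a product $\eta\alpha\in H^q_\cdh(T,\Omega^q)$. Set
\[ \xi=\delta(\eta\alpha)\qquad\text{and}\qquad\beta=\partial\xi\in K_0(T)^{(q+1)}. \]

The closed set $\{x\}\times H$ has dimension $q$. By Lemma~\ref{lem:moving}, $\beta$ vanishes on an open neighborhood $U$ of it. Let $Z=T\setminus U$. Since $H$ is proper, the image of $Z\cap(X\times H)$ in $X$ is closed, and it does not contain $x$. Shrinking $X$, we may assume that $U$ contains $X\times H$.

The set $Z\cup(X\times\{o\})$ is now closed in $X\times\PP^{q+1}$ and contained in $X\times\Aff^{q+1}$. With its reduced structure, it is proper and affine over $X$, hence finite over $X$. Let $F$ be an algebraic closure of the fraction field $K$ of $R$. We conclude that the geometric generic fiber $Z_F$ is a finite subset of $F^{q+1}\setminus\{o\}$, and that \emph{the coordinates of its points are integral over $R$}.

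Since $\beta|_U=0$, the sequence \eqref{eq:MV} for $U$ shows that $\xi|_U$ is the sum of the images of two classes
\[ \gamma'\in H^{2q+1}(\QQ(q+1)^{\Aff}(U))\qquad\text{and}\qquad b'\in H^{2q+1}(\Fil^{q+1}(U)). \]
Let $b\in H^q(U,\Omega^{q+1})$ be the image of $b'$ under \eqref{eq:edge}.

Let $U^\circ$ be the part of $U$ lying over the smooth locus of $X$. By Theorem~\ref{thm:EM}, the restriction of $\gamma'$ to $U^\circ$ is a class $\gamma\in K_1(U^\circ)^{(q+1)}$. The same theorem gives $\Fil^w(U^\circ)\simeq\Fil^w_\cdh(U^\circ)$ for all $w$. As $U^\circ$ is smooth over $k$, this is the usual Hodge filtration on the de Rham complex, so the composite of $\delta$ and \eqref{eq:edge} on $U^\circ$ is $\pm d$. We obtain
\begin{equation}\label{eq:key}
\pm d(\eta\alpha)=\ch\gamma+b|_{U^\circ}\quad\text{in }H^q(U^\circ,\Omega^{q+1}).
\end{equation}

Pull \eqref{eq:key} back to $V_F\setminus Z_F$ and apply $\Lambda$. Lemma~\ref{lem:Lambda}(2) and Proposition~\ref{prop:cycles} give
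\[ \pm(q+1)\alpha=\sum_{z\in Z_F}n_z\,z^*\lambda+\Lambda(b)\quad\text{in }\Omega^q_F. \]
The class $b$ is defined on all of $U$, which contains $X\times H$, so $\Lambda(b)$ comes from $\Omega^q_R$. Let $K'$ be the extension of $K$ generated by the coordinates of the points of $Z_F$, and let $S$ be the normalization of $R$ in $K'$. These coordinates lie in $S$, so each $z^*\lambda$ comes from $\Omega^q_S$. Since $\Omega^q_{K'}\to\Omega^q_F$ is injective, we have $\alpha\in\Omb^q_S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The sheaves $\Omega^q_{X,h}$ are coherent, and they vanish for $q>n$. Apply Proposition~\ref{prop:local} to finitely many generators of these sheaves near each closed point. By quasi-compactness, $X$ has a finite affine cover such that, on each member, the sheaves $\Omega^q_{X,h}$ are generated by finitely many forms that become K\"ahler forms on finite covers.

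Let $K'$ be any finite Galois extension of $k(X)$ that contains the function fields of all these covers, and let $f\colon X'\to X$ be the normalization of $X$ in $K'$. K\"ahler forms pull back to K\"ahler forms, so the $\OO_X$-module $(f_*\Omb^q_{X'})^G$ contains our generators. It therefore contains $\Omega^q_{X,h}$. Lemma~\ref{lem:easy} gives the opposite inclusion. This proves (1) and (3), and (2) is the case $q=n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rational}]
If (1) holds, then $\Omega^{[q]}_X=\Omega^q_{X,h}$ by \cite[Cor.~1.12]{KS21}, so Theorem~\ref{thm:main} gives (2). Clearly (2) implies (3). If (3) holds, we may pass to a Galois closure and apply Lemma~\ref{lem:easy} to get $\omega_X=\pi_*\omega_Y$. For a Cohen--Macaulay variety, this is equivalent to (1) \cite[Lem.~5.12]{KM98}.
\end{proof}

The form $\sum_{i=1}^N\operatorname{pr}_i^*(z_0\,dz_1\wedge\cdots\wedge dz_q)$ on $(\Aff_k^{q+1})^N$ is symmetric. By Lemma~\ref{lem:easy}, it defines an h-differential $\mu_N$ on $\Sym^N\Aff_k^{q+1}$. These forms are universal:

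\begin{corollary}\label{cor:sym}
Let $X$ be a normal affine $k$-variety, and let $\alpha\in\Gamma(X,\Omega^q_{X,h})$. For some $N$, there is a morphism $\varphi\colon X\to\Sym^N\Aff_k^{q+1}$ such that $\alpha=\varphi^*\mu_N$.
\end{corollary}
\begin{proof}
The cover $X'$ of Theorem~\ref{thm:main} is affine, so we may write
\[ \frac{1}{|G|}f^*\alpha=\sum_{j=1}^r a_{j0}\,da_{j1}\wedge\cdots\wedge da_{jq} \]
with $a_{ji}\in\OO(X')$. Set $N=r|G|$. The Galois conjugates of the tuples $(a_{j0},\dots,a_{jq})$ define a map $X'\to(\Aff_k^{q+1})^N$, which descends to a map $\varphi\colon X\to\Sym^N\Aff_k^{q+1}$. Summing the displayed equation over $G$ gives $f^*\alpha=f^*\varphi^*\mu_N$, and $f^*$ is injective.
\end{proof}

We now show that Theorem~\ref{thm:main} fails for $\CC$-linear forms on complex varieties.

\begin{example}\label{ex:cubic}
Let $\tau\in\CC$ be transcendental, and let $X\subseteq\Aff^4_\CC$ be defined by
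\[ g=x^3+y^3+z^3+w^3+\tau xyz. \]
This cone has a rational singularity, so the residue $\alpha$ of $dx\wedge dy\wedge dz\wedge dw/g$ extends to a resolution. Suppose $\alpha$ becomes a $\CC$-linear K\"ahler form on a finite cover, which we may take to be Galois.

Spread out $X$, the cover, and an expression $\alpha=\sum a_0\,da_1\wedge da_2\wedge da_3$ over a smooth affine $\overline{\QQ}$-variety $B$. Then $\tau$ is a nonconstant function on $B$, and $X$ spreads out to the hypersurface $\cX\subseteq B\times\Aff^4$ defined by $g$. Read the expression for $\alpha$ as an absolute form, and average it over the Galois group. By Lemma~\ref{lem:easy}, the result is a $3$-form $\widetilde\alpha$ on the smooth locus of $\cX$ that restricts to $\alpha$ on the fibers. Restricting to a general curve in $B$ and shrinking, we may assume that $\tau\colon B\to\Aff^1$ is \'etale.

The canonical sheaf of $\cX$ is now generated by $d\tau\wedge\alpha$. Thus $\widetilde\alpha=\iota_v(d\tau\wedge\alpha)$ for a vector field $v$ on the smooth locus, and $v(\tau)=1$. Since $\cX$ is normal, $v$ is a derivation of $\OO(\cX)$. Apply it to the relation $g=0$, restrict to a general fiber, and set $w=0$. We find that $xyz$ lies in the Jacobian ideal of the smooth plane cubic $x^3+y^3+z^3+\tau xyz$. This is a contradiction: modulo that ideal, the Hessian of the cubic is nonzero and equals $(216+8\tau^3)xyz$.
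\end{example}

\section{A finite cover criterion for klt singularities}\label{sec:klt}

Let $X=\Spec R$, $\Delta$, and $\sigma$ be as in Theorem~\ref{thm:multiplier}. Given a prime divisor $E$ on a normal birational model of $X$, write $\ord_E$ for the order of vanishing along $E$ of a function or a pluricanonical form. The log discrepancy of $E$ is $A(E)=1+\frac1m\ord_E\sigma$, and
\begin{equation}\label{eq:J}
\cJ(X,\Delta)=\{u\in R:\ord_Eu+A(E)>0\text{ for all }E\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:multiplier}]
Choose a finite extension $K_1$ of $K$ over which $\sigma^{1/m}$ is defined, and let $X_1$ be the normalization of $X$ in $K_1$. Every prime divisor $E_1$ over $X_1$ lies above a prime divisor $E$ over $X$, and every $E$ arises in this way; see the proof of \cite[Prop.~5.20]{KM98}. Let $e$ be the ramification index of $E_1$ over $E$. For nonzero $u\in R$, the Hurwitz formula gives
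\[ \ord_{E_1}(u\,\sigma^{1/m})+1=e\,(\ord_Eu+A(E)). \]
The left side is an integer. Hence, by \eqref{eq:J}, we have $u\in\cJ(X,\Delta)$ if and only if $u\,\sigma^{1/m}$ has no pole along any $E_1$. This holds if and only if $u\,\sigma^{1/m}$ is regular on a resolution of $X_1$.

The variety $X_1$ is affine. By Theorem~\ref{thm:main} and Lemma~\ref{lem:easy}, a rational $n$-form on $X_1$ is regular on a resolution if and only if it lies in $\Omb^n_S$ for some finite cover $\Spec S\to X_1$. The union of these modules is $\Omb^n_{R^+}$, which proves the formula. Finally, $(X,\Delta)$ is klt if and only if $1\in\cJ(X,\Delta)$.
\end{proof}

\begin{remark}
Despite Example~\ref{ex:cubic}, these criteria can be used on complex varieties. A complex pair is a base change of the generic fiber of a family of pairs over a $\overline{\QQ}$-variety. Multiplier ideals commute with localization and with extension of the base field, so Theorem~\ref{thm:multiplier} for the total space of the family computes the multiplier ideal of the original pair.
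\end{remark}

\begin{remark}\label{rem:HMS}
Suppose $X=\Spec R$ is a variety over $\overline{\QQ}$ with rational singularities. We recover the result of \cite{Har98,MS97} that its reduction $R_p$, over $\kappa=\overline{\mathbb F}_p$, is $F$-rational for $p\gg0$. Let $C$ denote the Cartier operator on $n$-forms. As $R_p$ is Cohen--Macaulay, we must show that $\omega_{R_p}=\sum_eC^e(c\,\omega_{R_p})$ for each nonzero $c\in R_p$; see \cite[\S2]{BST15}.

Spreading out Corollary~\ref{cor:rational}(3) gives a generically separable finite cover $\Spec S_p\to\Spec R_p$ such that $\omega_{R_p}$ is generated by forms $\Tr(a_0\,da)$. Here $a_i\in S_p$ and $da=da_1\wedge\cdots\wedge da_n\neq0$. The elements $a_1,\dots,a_n$ form a transcendence basis, so $sc$ is a nonzero element of $\kappa[a_1,\dots,a_n]$ for some $s\in S_p$. If $p^e$ exceeds the degree of this polynomial, there is a scalar multiple $h$ of a monomial with $C^e(hsc\,da)=da$. Since $C$ commutes with the trace, we have
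\[ \Tr(a_0\,da)=C^e\bigl(c\,\Tr(a_0^{p^e}hs\,da)\bigr)\in C^e(c\,\omega_{R_p}), \]
as required.
\end{remark}

\end{document}
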